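\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\DeclareMathOperator{\dimh}{dim_{\mathsf{H}}}
\DeclareMathOperator{\RE}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\loc}{\mathrm{loc}}

\title[Dimension gap for complex H\'enon maps]{An analogue of Zdunik's theorem and a dimension gap for complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of A.~Zdunik states that, apart from three explicit families, the measure of maximal entropy of a rational map has smaller dimension than the Julia set. We prove that the same inequality holds, without exceptions, for polynomial automorphisms of $\C^2$ with positive entropy. Every such automorphism also has saddle cycles with Lyapunov exponents on both sides of the exponent of the measure of maximal entropy. We obtain these results by showing that the unstable multipliers on any horseshoe are non-arithmetic. The strategy is adapted from the work of Morris and Sert on self-affine measures, and our non-arithmeticity theorem takes the place of the theorem of Benoist in their argument. The proof also uses symbolic dynamics due to Sarig and Ben Ovadia, and a theorem of Cantat and Dujardin on slices of Julia sets.
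\end{abstract}

\maketitle

\section{Introduction}

A \emph{complex H\'enon map} will mean in this article a finite composition $f$ of maps of $\C^2$ of the form $(z,w)\mapsto(P(z)-aw,z)$, where $a\neq0$ and $P$ is a polynomial of degree at least two. Up to conjugacy these are all the polynomial automorphisms of $\C^2$ with positive entropy \cite{FM}. In particular the iterates and the inverse of $f$ are conjugate to maps of this kind. We write $d\geq2$ for the degree of $f$ and $\delta$ for its Jacobian determinant, which is constant.

Let $K^+$ and $K^-$ be the sets of points with bounded forward and bounded backward orbit, and let $J^\pm:=\partial K^\pm$. On the compact set $K:=K^+\cap K^-$ the map $f$ has topological entropy $\log d$ and a unique measure of maximal entropy $\mu$ \cite{BLS}. The support of $\mu$ is the \emph{Julia set} $J^*$. An ergodic measure $\nu$ on $K$ has two Lyapunov exponents $\chi^+(\nu)\geq\chi^-(\nu)$, whose sum is $\log|\delta|$. If $\chi^+(\nu)>0>\chi^-(\nu)$ we call $\nu$ \emph{hyperbolic}. In this case $\nu$ is exact-dimensional and
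\begin{equation}\label{eq:young}
\dim\nu=\frac{h(\nu)}{\chi^+(\nu)}+\frac{h(\nu)}{|\chi^-(\nu)|},
\end{equation}
where the first term is its dimension along unstable manifolds \cite{LY,BPS}. The measure $\mu$ is hyperbolic \cite{BS3}.

Our motivation is the following theorem in one complex variable \cite{Zd}.

\begin{theorem}[Zdunik]\label{th:zdunik}
Let $R$ be a rational map of degree at least two which is not conjugate to a power map, a Chebyshev polynomial (up to sign) or a Latt\`es map. Then the dimension of the measure of maximal entropy of $R$ is strictly less than the Hausdorff dimension of its Julia set.
\end{theorem}

Theorem \ref{th:zdunik} has been extended to several variables in the case where the measure is absolutely continuous. This characterises Latt\`es maps among endomorphisms of projective space \cite{BD} and Kummer examples among automorphisms of projective surfaces \cite{CDu}. For H\'enon maps, Bedford and Kim \cite{BK} showed that $J^+$ is never a smooth manifold. Cantat and Dujardin \cite{CD} showed that even its complex slices are never smooth curves, and applied related methods to the fields of definition of multipliers.

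These results concern smooth objects, and leave open the possibility that $\mu$ has full dimension in a fractal Julia set. For a given hyperbolic map one can exclude this by finding two cycles with different exponents. Damanik, Gorodetski and Yessen did so for the Fibonacci trace map, in proving a conjecture of Simon \cite{DGY}, and measures of maximal dimension for hyperbolic H\'enon maps were studied by Wolf \cite{Wo}. However, a comparison of particular cycles is not available for an arbitrary map of arbitrary degree. To our knowledge the analogue of Theorem \ref{th:zdunik} has not been established even for the class of hyperbolic H\'enon maps.

If $q$ is a saddle point with $f^nq=q$, let $\lambda_n(q)$ denote the expanding eigenvalue of $D_qf^n$ and put $\chi^+(q):=\frac1n\log|\lambda_n(q)|$. Our main result is as follows.

\begin{theorem}\label{th:main}
Let $f$ be a complex H\'enon map with measure of maximal entropy $\mu$. Then:
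\begin{enumerate}[(i)]
\item There is an ergodic hyperbolic measure $\nu$ on $J^*$ with $\dim\nu>\dim\mu$. In particular
\[\dim\mu<\dimh J^*.\]
\item There is an ergodic hyperbolic measure $\nu$ on $J^*$ with $h(\nu)/\chi^+(\nu)>\log d/\chi^+(\mu)$.
\item There are saddle periodic points $q_1,q_2$ with $\chi^+(q_1)<\chi^+(\mu)<\chi^+(q_2)$.
\end{enumerate}
\end{theorem}

No assumption is made on hyperbolicity, on the Jacobian, or on the connectedness of $J^*$. The analogous statement fails for hyperbolic monomial maps of $(\C^*)^2$, and also for suitable piecewise affine horseshoes, so any proof has to use the global dynamics of $f$ on $\C^2$.

Let us describe the proof, beginning with the special case in which $J^*$ is a hyperbolic set coded by the full shift on $d$ symbols. Then $\mu$ is a Bernoulli measure. Write $\lambda(w)$ for the unstable multiplier of the cycle coded by a word $w$. If $\mu$ has maximal dimension then it is also the equilibrium state of a multiple of the geometric potential. The Gibbs inequality then makes $d^{-|w|}$ comparable to a fixed power of $|\lambda(w)|$. Replacing words by their powers removes the constant of comparison and gives
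\begin{equation}\label{eq:mult}
|\lambda(ww')|=|\lambda(w)|\,|\lambda(w')|.
\end{equation}
This reasoning is the key idea of Morris and Sert \cite{MS}. They used it to show that a self-affine measure of an irreducible system cannot attain the affinity dimension, when the latter is less than the ambient dimension, unless the system consists of similitudes. In their setting $\lambda(w)$ is an eigenvalue of a product of finitely many matrices, and \eqref{eq:mult} contradicts Benoist's theorem on Zariski-dense semigroups \cite{Be}.

Here the derivative is not locally constant and there is no algebraic group to which Benoist's theorem could be applied. Most of this article is devoted to a replacement for it, Theorem \ref{th:tech}. We first express \eqref{eq:mult} as the vanishing of a cross-ratio, the temporal distance function. Its expansion at a saddle contains a product of two slopes, one of stable and one of unstable manifolds, and we show that one of the two slopes must be holomorphic. We then show that the corresponding lamination extends to a holomorphic foliation. Finally we extend the resulting linearisation of the saddle to an entire map of $\C^2$, and deduce that a slice of $J^+$ or $J^-$ is a straight line. This is excluded by \cite{CD}.

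Several of these steps have precedents. Expansions of multipliers along homoclinic orbits are used in \cite{EvS,JX,CD}. The slopes just mentioned are versions of the templates of Tsujii and Zhang \cite{TZ}, and products of templates occur in the expansions of Gogolev, Leguil and Rodriguez Hertz for real three-dimensional flows \cite{GLR}. The passage from regularity along two transverse families of leaves to joint regularity is in the spirit of Journ\'e's lemma \cite{Jo}. The use of non-polar sets to prove convergence of a formal series follows P\'erez-Marco \cite{PM}.

The article is structured as follows. In \S\ref{se:thermo} we recall the necessary thermodynamic formalism and state Theorem \ref{th:tech}, and in \S\ref{se:main} we deduce Theorem \ref{th:main} from it. Section \ref{se:rev} reviews horseshoes and potential theory. Section \ref{se:slopes} proves that one of the slopes is holomorphic, and \S\ref{se:tech} completes the proof of Theorem \ref{th:tech}.

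\section{Thermodynamic formalism and the main technical theorem}\label{se:thermo}

Let $(\Sigma,\sigma)$ be an irreducible, locally compact, two-sided countable Markov shift of finite entropy. For a bounded H\"older function $\psi\colon\Sigma\to\R$ put $S_n\psi:=\sum_{i<n}\psi\circ\sigma^i$. The \emph{pressure} $P(\psi)$ is the supremum of $h(m)+\int\psi\,dm$ over invariant probability measures $m$, or equivalently over ergodic ones. A measure attaining it is an \emph{equilibrium state}. The next result is contained in the description of equilibrium states by Buzzi and Sarig \cite{BuS}; see \cite{Sa1} for the reduction to one-sided shifts.

\begin{proposition}\label{pr:gibbs}
If $m$ is an equilibrium state of $\psi$, then $m$ has full support, and for each symbol $a$ there is $C>0$ such that
\[C^{-1}\leq\frac{m([x_0\cdots x_n])}{\exp(S_n\psi(x)-nP(\psi))}\leq C\]
whenever $\sigma^nx=x$ and $x_0=a$.
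\end{proposition}

We call this the \emph{Gibbs inequality}. Let $\Sigma^\#$ be the set of sequences in which some symbol occurs infinitely often in the past and some symbol occurs infinitely often in the future. This set carries every invariant probability measure.

\begin{proposition}\label{pr:coding}
Let $f$ be a complex H\'enon map. There exist a shift $\Sigma$ as above, a H\"older map $\pi\colon\Sigma\to J^*$ with $\pi\circ\sigma=f\circ\pi$, and $\chi_0>0$ such that:
\begin{enumerate}[(i)]
\item $\pi$ is finite-to-one on $\Sigma^\#$, and so preserves the entropy of invariant measures;
\item $\mu=\pi_*\hat\mu$ for an ergodic measure $\hat\mu$ of maximal entropy $\log d$ on $\Sigma$;
\item there is an invariant splitting $T_{\pi x}\C^2=E^s(x)\oplus E^u(x)$ into complex lines, H\"older continuous in $x\in\Sigma$, such that for every ergodic measure on $\Sigma$ the exponent on $E^u$ is at least $\chi_0$ and that on $E^s$ is at most $-\chi_0$.
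\end{enumerate}
\end{proposition}

\begin{proof}
Restrict $f$ to a ball containing the $1$-neighbourhood of $K$, and extend it to a diffeomorphism of $S^4$. Ben Ovadia's extension \cite{BO} of Sarig's theorem \cite{Sa2} gives a locally compact Markov shift and a H\"older semiconjugacy $\pi$ which satisfy (i). It also gives an ergodic lift $\hat\mu$ of $\mu$, and a splitting into real subspaces with the properties in (iii).

Pass to a higher block presentation in which the image of each $1$-cylinder has diameter less than $1$, and discard the edges of $\hat\mu$-measure zero. The resulting shift $\Sigma$ is irreducible because $\hat\mu$ is ergodic. Every orbit in $\pi(\Sigma)$ stays within distance $1$ of $K$, so it is a bounded orbit of $f$. Hence $\hat\mu$ has maximal entropy. It has full support by Proposition \ref{pr:gibbs}, so $\pi(\Sigma)\subseteq J^*$. The subspaces $E^s,E^u$ are complex at periodic points, hence everywhere by continuity. Their dimensions are constant by irreducibility.
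\end{proof}

The \emph{geometric potential} $\varphi(x):=\log\|D_{\pi x}f|_{E^u(x)}\|$ is bounded and H\"older continuous on $\Sigma$. If $\hat\nu$ is ergodic then $\pi_*\hat\nu$ is hyperbolic and $\chi^+(\pi_*\hat\nu)=\int\varphi\,d\hat\nu$.

By a \emph{horseshoe} we mean an infinite, compact, locally maximal hyperbolic set of saddle type on which $f$ is conjugate to an irreducible subshift of finite type. The main technical result of this article is the following.

\begin{theorem}\label{th:tech}
Let $\Lambda$ be a horseshoe of a complex H\'enon map $f$, and let $\psi\colon\Lambda\to\R$ be locally constant. Then the numbers
\[\log|\lambda_n(q)|-\sum_{i=0}^{n-1}\psi(f^iq),\qquad n\geq1,\quad q\in\Lambda,\quad f^nq=q,\]
generate a dense subgroup of $\R$.
\end{theorem}

In particular the geometric potential of a horseshoe is never cohomologous to a locally constant function, and \eqref{eq:mult} cannot hold for all pairs of words.

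\section{Proof of Theorem \ref{th:main} conditional on Theorem \ref{th:tech}}\label{se:main}

\subsection{The measure of maximal entropy is not a geometric equilibrium state}

\begin{proposition}\label{pr:noteq}
For every real $\tau\neq0$, the measure $\hat\mu$ is not an equilibrium state of $-\tau\varphi$.
\end{proposition}

\begin{proof}
Suppose that it is, and fix a symbol $a$. Let $x$ satisfy $\sigma^nx=x$ and $x_0=a$. Apply the Gibbs inequalities for the potentials $0$ and $-\tau\varphi$ to $x$, regarded as a point of period $kn$. Taking $k$-th roots and letting $k\to\infty$ we obtain
\begin{equation}\label{eq:const}
\log|\lambda_n(\pi x)|=S_n\varphi(x)=nc,\qquad c:=\frac{\log d-P(-\tau\varphi)}{\tau}.
\end{equation}

Since $\Sigma$ has positive entropy there are distinct loops $w,w'$ at $a$ of the same length $n$. Let $X\subset\Sigma^\#$ be the compact $\sigma^n$-invariant set of their concatenations. By Proposition \ref{pr:coding}(iii), $\pi(X)$ is a uniformly hyperbolic set for $f^n$. It contains the fixed point $p:=\pi(\cdots www\cdots)$ and the point $z:=\pi(\cdots ww'w\cdots)$. Since $\pi$ is finite-to-one we have $z\neq p$, so $z$ is a transverse homoclinic point of $p$.

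The maximal $f^n$-invariant set in a suitable small neighbourhood of $p$ and the $f^n$-orbit of $z$ is a horseshoe $\Lambda$. Its orbits alternate long stays near $p$ with excursions along the orbit of $z$. By expansivity each of them is the image under $\pi$ of the corresponding concatenation of $w$ and $w'$. Hence \eqref{eq:const} applies to every cycle in $\Lambda$. This contradicts Theorem \ref{th:tech} for $f^n$ with $\psi\equiv nc$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
For $\chi>\max\{0,\log|\delta|\}$ define
\[H(\chi):=\left(\frac1\chi+\frac1{\chi-\log|\delta|}\right)^{-1}.\]
This function is concave, with positive derivative. By \eqref{eq:young} we have $h(\nu)=H(\chi^+(\nu))\dim\nu$ for every ergodic hyperbolic measure $\nu$. Suppose that (i) fails, and let $\tau:=H'(\chi^+(\mu))\dim\mu>0$. For every ergodic $\hat\nu$ on $\Sigma$, concavity gives
\[h(\hat\nu)\leq H\Big(\int\varphi\,d\hat\nu\Big)\dim\mu\leq h(\hat\mu)+\tau\Big(\int\varphi\,d\hat\nu-\int\varphi\,d\hat\mu\Big).\]
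So $\hat\mu$ is an equilibrium state of $-\tau\varphi$, contrary to Proposition \ref{pr:noteq}. This proves (i). The same argument with $H(\chi)=\chi$, and with $\log d/\chi^+(\mu)$ in place of $\dim\mu$, proves (ii).

Suppose that $\chi^+(q)\geq\chi^+(\mu)$ for all saddles $q$. By closing up typical orbits in $\Sigma$ we find that $\int\varphi\,d\hat\nu\geq\int\varphi\,d\hat\mu$ for all ergodic $\hat\nu$. Since $\hat\mu$ maximises entropy, it is then an equilibrium state of $-\varphi$, which is impossible. The opposite inequality is excluded in the same way using $+\varphi$. This proves (iii).

\section{Review of horseshoes and potential theory}\label{se:rev}

We use standard facts about hyperbolic sets, for which see \cite{KH}. Throughout, $\Lambda$ is a horseshoe of $f$ and $\Omega$ is a nonzero constant holomorphic $2$-form, so that $f^*\Omega=\delta\Omega$.

\subsection{Parallel covectors}\label{ss:cov}
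Since $\Lambda$ is a Cantor set we can choose H\"older covector fields $e,e'$ on $\Lambda$ with kernels $E^s,E^u$ respectively and with $e\wedge e'=\Omega$. Then
\[f^*e_{fz}=\kappa(z)e_z,\qquad f^*e'_{fz}=\frac{\delta}{\kappa(z)}e'_z\]
for a H\"older function $\kappa\colon\Lambda\to\C^*$. Put $\kappa_n(z):=\prod_{i<n}\kappa(f^iz)$. If $f^nq=q$ then $\kappa_n(q)=\lambda_n(q)$.

For $z\in\Lambda$ and $z'\in W^s_\loc(z)$ define
\[\theta_z(z'):=\lim_{n\to\infty}\kappa_n(z)^{-1}(D_{z'}f^n)^*e_{f^nz},\]
where $e_{f^nz}$ is regarded as a constant covector on $\C^2$. Bounded distortion gives $\|D_{z'}f^n\|\leq C|\kappa_n(z)|$, and $D_{f^nz'}f-D_{f^nz}f$ is exponentially small. So the convergence is uniform. The field $\theta_z$ is therefore holomorphic along the leaf and continuous in $z$, and it is nowhere zero if the local leaves are small. It annihilates the tangent line of the leaf, and $f^*\theta_{fz}=\kappa(z)\theta_z$. In the same way $f^{-1}$ and $e'$ define a field $\theta'_z$ along $W^u_\loc(z)$. At points $z'\in\Lambda$ of the respective leaves,
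\begin{equation}\label{eq:theta}
\theta_z(z')=e_{z'}\prod_{n\geq0}\frac{\kappa(f^nz')}{\kappa(f^nz)},\qquad
\theta'_z(z')=e'_{z'}\prod_{n\geq1}\frac{\kappa(f^{-n}z')}{\kappa(f^{-n}z)}.
\end{equation}
By \eqref{eq:theta} and the identity theorem, moving the base point $z$ within its leaf multiplies $\theta_z$ or $\theta'_z$ by a constant.

Let $v_z$ be the vector field tangent to $W^s_\loc(z)$ defined by $\Omega(\cdot,v_z)=\theta_z$. Its flow line through $z$ is defined on a disc of complex times whose radius is independent of $z$. We have $Df^n\,v_z=\delta^n\kappa_n(z)^{-1}v_{f^nz}$, and this factor tends to zero. Pulling back by $f^n$ shows that
\begin{equation}\label{eq:entire}
\text{the flow line of $v_z$ through $z$ extends to an entire map }\C\to W^s(z).
\end{equation}

\subsection{Coordinates at a saddle}\label{ss:coord}
Let $p\in\Lambda$ be a fixed point with multipliers $\lambda,\rho$, where $|\rho|<1<|\lambda|$ and $\lambda\rho=\delta$. Define
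\[\gamma:=-\frac{\log|\rho|}{\log|\lambda|},\qquad k:=\lceil1+\gamma\rceil,\qquad l:=\lceil1+1/\gamma\rceil.\]
We do not assume that $f$ is linearisable at $p$, and resonances are allowed.

\begin{lemma}\label{le:coord}
There are holomorphic coordinates $(x,y)$ centred at $p$ in which $f=(f_1,f_2)$ satisfies
\[f_1=\lambda x+O(x^ky),\qquad f_2=\rho y+O(xy^l),\]
and $\Omega=e^L\,dx\wedge dy$ with $L=0$ on both axes.
\end{lemma}

\begin{proof}
Begin with coordinates in which the axes are invariant and $f$ is linear on each. Multiplying $x$ by $\prod_{n\geq0}\lambda^{-1}\partial_xf_1(0,\rho^ny)$ gives $f_1=\lambda x+O(x^2)$. Suppose that $f_1=\lambda x+x^ig(y)+O(x^{i+1})$ with $2\leq i<k$, where necessarily $g(0)=0$. Since $|\lambda^{i-1}\rho|<1$, the equation $\lambda h(y)-\lambda^ih(\rho y)=g(y)$ has a holomorphic solution with $h(0)=0$. Replacing $x$ by $x+x^ih(y)$ removes the term of order $i$. This gives the form of $f_1$, and $f_2$ is treated in the same way using $f^{-1}$. The Jacobian of $(f_1,f_2)$ equals $\delta$ on the axes, so $L$ is $f$-invariant and hence constant there. Rescaling $y$ makes this constant zero.
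\end{proof}

Let $A$ be the set of small $t$ with $(t,0)\in\Lambda$, and $B$ the set of small $r$ with $(0,r)\in\Lambda$. We shrink these sets freely. They are perfect, they have positive Hausdorff dimension in every neighbourhood of $0$, and they satisfy $\lambda^{-1}A\subset A$ and $\rho B\subset B$. The \emph{homoclinic} values, those which give points of $W^s(p)\cap W^u(p)$, are dense in $A$ and in $B$.

The local stable manifold of $(t,0)$ and the local unstable manifold of $(0,r)$ are graphs over a fixed disc,
\[V_t=\{x=\xi_t(y)\},\qquad H_r=\{y=\eta_r(x)\}.\]
They meet in one point $z_{tr}$, and these points form a neighbourhood of $p$ in $\Lambda$. Let $\theta_t$ and $\theta'_r$ be the fields of \S\ref{ss:cov} along $V_t$ and $H_r$, normalised so that
\[\theta_t=e^{\alpha_t(y)}\big(dx-\xi_t'(y)\,dy\big),\qquad\theta'_r=e^{\beta_r(x)}\big(dy-\eta_r'(x)\,dx\big)\]
with $\alpha_t(0)=\beta_r(0)=0$. The functions $\xi_t,\eta_r,\alpha_t,\beta_r$ are holomorphic and uniformly bounded. Along the axes $\theta_0=dx$ and $\theta'_0=dy$, since in each case the ratio of the two sides is $f$-invariant.

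\subsection{The temporal distance function}
Define a continuous function $\Delta$ on $A\times B$, with $\Delta(0,0)=0$, by
\begin{equation}\label{eq:Delta}
e^{\Delta(t,r)}:=\prod_{n\in\Z}\frac{\kappa(f^nz_{tr})\,\kappa(p)}{\kappa(f^nz_{t0})\,\kappa(f^nz_{0r})}.
\end{equation}
Let $W(t,r)$ be the value of $\theta_t\wedge\theta'_r/\Omega$ at $z_{tr}$. By \eqref{eq:theta}, the product \eqref{eq:Delta} equals $W(t,r)W(0,0)/(W(t,0)W(0,r))$. With our normalisations $W(t,0)=W(0,r)=1$. Writing $z_{tr}=(x,y)$ we therefore have
\begin{equation}\label{eq:Delta-coord}
\Delta(t,r)=\alpha_t(y)+\beta_r(x)+\log\big(1-\xi_t'(y)\eta_r'(x)\big)-L(x,y).
\end{equation}

If $t$ and $r$ are homoclinic then so is $z_{tr}$. For large $n$ let $q^n_{tr}\in\Lambda$ be the point of period $n$ which shadows the central $n$ points of its orbit. Exponential shadowing gives $\lambda_n(q^n_{tr})/\lambda^n\to\prod_{i\in\Z}\kappa(f^iz_{tr})/\lambda$. Hence
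\begin{equation}\label{eq:Delta-per}
e^{\Delta(t,r)}=\lim_{n\to\infty}\frac{\lambda_n(q^n_{tr})\,\lambda_n(p)}{\lambda_n(q^n_{t0})\,\lambda_n(q^n_{0r})}.
\end{equation}

\subsection{Potential theory and a theorem of Cantat and Dujardin}
The Green function $G^+:=\lim_n d^{-n}\log^+\|f^n\|$ is continuous and plurisubharmonic, vanishes exactly on $K^+$, is pluriharmonic elsewhere, and satisfies $G^+\circ f=dG^+$ \cite{BS1}.

In the following classical statements $D\subset\C$ is a disc and $E\subset D$ is compact and non-polar, for example of positive Hausdorff dimension. See \cite{Ra} for the first two, \cite[\S2.6]{Ho} for the third and \cite[Chapter 8]{Ha} for the last.
\begin{enumerate}[(P1)]
\item If $D'\supset\overline D$ is a larger disc, there is $\omega>0$ such that $\sup_Dv\leq(1-\omega)\sup_{D'}v$ for every subharmonic $v\geq0$ on $D'$ which vanishes on $E$.
\item If subharmonic functions $v_j$ on $D$ are uniformly bounded above and tend to $-\infty$ pointwise on $E$, then they tend to $-\infty$ locally uniformly on $D$.
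\item If $U$ is continuous and plurisubharmonic on $D\times\C$, and $U<c$ on $D\times\{0\}$ and on $E\times\C$, then $U<c$ everywhere. Indeed, minus the logarithm of the radius of the largest vertical disc in $\{U<c\}$ centred at $(x,0)$ is subharmonic in $x$ or identically $-\infty$, and it equals $-\infty$ on $E$.
\item If $g\geq0$ is continuous and subharmonic on $\C$, with at most polynomial growth, then $\{g>0\}$ has finitely many components.
\end{enumerate}

Cantat and Dujardin \cite{CD} proved that a complex slice of $J^+$ or $J^-$ is never a smooth curve. We need only the following case.

\begin{theorem}[Cantat--Dujardin]\label{th:cd}
If $p$ is a saddle periodic point of a complex H\'enon map, then $J^+\cap W^u_\loc(p)$ is not a $C^1$ curve in any neighbourhood of $p$.
\end{theorem}

\section{The slopes of the invariant laminations}\label{se:slopes}

\subsection{Overview}
From now on we suppose that Theorem \ref{th:tech} fails, so that the numbers in its statement all lie in $c\Z$ for some $c\geq0$. This assumption persists when $f$ is replaced by an iterate and $\Lambda$ by one of its transitive pieces. Define
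\[s(t):=\xi_t'(0),\qquad u(r):=\eta_r'(0),\qquad a(t):=\alpha_t'(0),\qquad b(r):=\beta_r'(0).\]
We call a function on $A$ or $B$ \emph{holomorphic}, or \emph{real-analytic}, if near $0$ it is the restriction of a function with that property. The objective of this section is the following.

\begin{proposition}\label{pr:slope}
After replacing $f$ by an iterate, the fixed point $p\in\Lambda$ can be chosen so that $s$ or $u$ is holomorphic.
\end{proposition}

The product $s(t)u(r)$ occurs in the expansion of \eqref{eq:Delta-coord}. We will isolate it by applying finite differences in both variables, which remove every term that is analytic in either one.

\subsection{The choice of saddle}

\begin{lemma}\label{le:cases}
After replacing $f$ by an iterate, the fixed point $p\in\Lambda$ can be chosen so that one of the following holds on $A\times B$:
\begin{enumerate}[(I)]
\item $\Delta=0$;
\item $\RE\Delta=0$, and none of $\lambda$, $\rho$, $\rho/\lambda$ is real.
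\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be any periodic point of $\Lambda$, made fixed by passing to an iterate, and let $t,r$ be small and homoclinic. The itinerary of $z_{tr}$ has the past of $z_{0r}$ and the future of $z_{t0}$, separated by a long stay at $p$. Since $\psi$ is locally constant, its sums over the two cycles in the numerator of \eqref{eq:Delta-per} add up to its sums over the two cycles in the denominator. Hence $\RE\Delta(t,r)\in c\Z$. By continuity and density, $\RE\Delta=0$ near $(0,0)$.

If some cycle has multipliers as in (II), we take $p$ in that cycle. Otherwise, whenever $q\in\Lambda$ and $f^nq=q$, one of the numbers $\lambda_n(q)$, $\delta^n/\lambda_n(q)$, $\delta^n/\lambda_n(q)^2$ is real. Let $n\to\infty$ in \eqref{eq:Delta-per} along a sequence for which $(\delta/|\delta|)^n\to1$. The fourth power of each of the four multipliers then has argument tending to zero. Thus $e^{4\Delta}=1$, and (I) follows by continuity.
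\end{proof}

We fix $p$ accordingly. The next lemma allows us to pass from real-analytic to holomorphic functions in case (II).

\begin{lemma}\label{le:unique}
Suppose that $\lambda\notin\R$. Then $A$ has two $\R$-independent tangent directions at each homoclinic value. A real-analytic germ at $0$ which vanishes on $A$ is zero.
\end{lemma}

\begin{proof}
If $t_0$ is homoclinic then some $f^m$ maps a neighbourhood of $(t_0,0)$ in the $x$-axis biholomorphically onto a neighbourhood of $(0,r_0)$ in some $H_{r_0}$. The points of $\Lambda$ on $H_{r_0}$ have $x$-coordinates $t(1+o(1))$ as $t\to0$ in $A$, by Lemma \ref{le:est} below. Taking $t=\lambda^{-n}t_1$ gives two independent directions. So a $C^1$ function which vanishes on $A$ has zero gradient at homoclinic values, hence on all of $A$. By induction, a real-analytic function which vanishes on $A$ has all derivatives zero at $0$.
\end{proof}

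\subsection{An expansion of the temporal distance}

\begin{lemma}\label{le:est}
Uniformly on a fixed disc, as $t\to0$ in $A$ and $r\to0$ in $B$,
\begin{align*}
\xi_t-t&=O\big(|t|^{1+\gamma}\log\tfrac1{|t|}\big),&\alpha_t&=O\big(|t|^{\gamma}\log\tfrac1{|t|}\big),\\
\eta_r-r&=O\big(|r|^{1+1/\gamma}\log\tfrac1{|r|}\big),&\beta_r&=O\big(|r|^{1/\gamma}\log\tfrac1{|r|}\big).
\end{align*}
Moreover, each of the following functions is holomorphic:
\begin{equation}\label{eq:scaling}
s(t/\lambda)-\tfrac\rho\lambda s(t),\qquad a(t/\lambda)-\rho\,a(t),\qquad u(\rho r)-\tfrac\rho\lambda u(r),\qquad b(\rho r)-\tfrac1\lambda b(r).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\xi_t$ and $\alpha_t$. Let $t_n:=\lambda^nt$, and let $N$ be the last time at which $t_n\in A$. Thus $|t_N|\asymp1$, $N\asymp\log(1/|t|)$ and $|\rho|^N\asymp|t|^\gamma$. Let $(x_n,y_n)\in V_{t_n}$ be the orbit of a point of $V_t$. Lemma \ref{le:coord} gives $x_{n+1}=\lambda x_n(1+O(|x_n|^{k-1}|y_n|))$ and $y_{n+1}=\rho y_n(1+O(|x_n|))$. It follows that $|x_n|\leq C|t_n|$ and $|y_n|\leq C|\rho|^n$ for $n\leq N$. Since $k-1\geq\gamma$ we obtain $|x_n|^{k-1}|y_n|\leq C|t|^\gamma$. Also $x_N/t_N=1+O(|y_N|)$. Multiplying these estimates gives $x_0/t=1+O(N|t|^\gamma)$, which is the bound on $\xi_t$.

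Evaluating the identity $f^*\theta_{\lambda t}=\lambda\theta_t$ on $\partial_x$ gives
\begin{equation}\label{eq:alpha}
\alpha_{t_n}(y_n)=\alpha_{t_{n+1}}(y_{n+1})+\log\frac{\partial_xf_1-\xi'_{t_{n+1}}(y_{n+1})\,\partial_xf_2}{\lambda},
\end{equation}
with the derivatives of $f$ taken at $(x_n,y_n)$. The last term is $O(|t_n|^\gamma|y_n|)=O(|t|^\gamma)$, and $\alpha_{t_N}(y_N)=O(|y_N|)$. Summing gives the bound on $\alpha_t$.

Finally, invariance of $E^s$ gives $\rho\,s(\lambda t)=\lambda s(t)+\partial_yf_1(t,0)$. Differentiating \eqref{eq:alpha} along $V_t$ at $y=0$ gives $a(t)=\rho\,a(\lambda t)+\lambda^{-1}\partial_x\partial_yf_1(t,0)$.
\end{proof}

Fix finite sets $A_0\subset A$ and $B_0\subset B$. Let $N,M\to\infty$ with $|N-M|\leq1$, and write
\[\varepsilon_1:=|\lambda|^{-N},\qquad\varepsilon_2:=|\rho|^N,\qquad\varepsilon:=\varepsilon_1\varepsilon_2.\]

\begin{lemma}\label{le:expand}
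For $t\in\lambda^{-N}A_0$ and $r\in\rho^MB_0$,
\begin{equation}\label{eq:expand}
\begin{split}
\Delta(t,r)={}&F_t(r)+G_r(t)-L(t,r)\\
&+t\,a(t)u(r)+r\,b(r)s(t)-s(t)u(r)+o(\varepsilon^2).
\end{split}
\end{equation}
Here $F_t$ and $G_r$ are uniformly bounded holomorphic functions on a fixed disc, and at the given points
\[F_t(r)=a(t)r+o(\varepsilon_2^2),\qquad G_r(t)=b(r)t+o(\varepsilon_1^2).\]
The three products in \eqref{eq:expand} are $O(N^2\varepsilon^2)$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:est} and Cauchy's estimates, the functions $\xi_t-t$ and $\eta_r-r$ are $O(N\varepsilon)$, together with their derivatives. Likewise $\alpha_t$ is $O(N\varepsilon_2)$ and $\beta_r$ is $O(N\varepsilon_1)$. All four functions vanish at $0$. This gives the last assertion.

The point $z_{tr}=(x,y)$ solves $x=\xi_t(y)$ and $y=\eta_r(x)$. Hence it lies within $O(N^2\varepsilon^2(\varepsilon_1+\varepsilon_2))=o(\varepsilon^2)$ of $(\xi_t(r),\eta_r(t))$, and we may substitute the latter point in \eqref{eq:Delta-coord}. Up to errors which are $o(\varepsilon^2)$, Taylor's formula gives
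\begin{align*}
\alpha_t(\eta_r(t))&=\alpha_t(r)+t\,a(t)u(r),\\
\beta_r(\xi_t(r))&=\beta_r(t)+r\,b(r)s(t),\\
\log(1-\xi_t'\eta_r')&=-s(t)u(r),\\
L(\xi_t(r),\eta_r(t))&=L(\xi_t(r),r)+L(t,\eta_r(t))-L(t,r).
\end{align*}
This is \eqref{eq:expand} with
\[F_t(r):=\alpha_t(r)+L(t,r)-L(\xi_t(r),r),\qquad G_r(t):=\beta_r(t)+L(t,r)-L(t,\eta_r(t)).\]
Finally $F_t(r)-a(t)r=O(N\varepsilon_2^3+N\varepsilon\varepsilon_2)=o(\varepsilon_2^2)$, and similarly for $G_r$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:slope}}
Fix an integer $m$ such that $|\lambda|^{-m}$ and $|\rho|^m$ are both less than $|\rho/\lambda|^2$. A \emph{test} on $A$ or $B$ is a finite linear combination $\ell$ of point evaluations, of the following kind.
\begin{itemize}
\item In case (I), $\ell$ has complex coefficients and annihilates the holomorphic polynomials of degree at most $m$.
\item In case (II), $\ell$ has real coefficients and annihilates all polynomials of degree at most $m$ in the variable and its conjugate.
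\end{itemize}
By linear algebra, a function annihilated by all tests is a polynomial of the corresponding type.

For tests $\ell$ on $A$ and $\ell'$ on $B$ put $\ell_N(\phi):=\ell(\phi(\lambda^{-N}\cdot))$ and $\ell'_M(\phi):=\ell'(\phi(\rho^M\cdot))$. By Taylor's formula these are $o(\varepsilon^2)$, uniformly on bounded families of holomorphic functions. In case (II) they are also $o(\varepsilon^2)$ on any real-analytic function.

We need the behaviour of tests on the four functions in \eqref{eq:scaling}. Suppose that $\phi(t/\lambda)=\vartheta\phi(t)+\sum_jh_jt^j$ on $A$, where the series converges and $|\vartheta|>|\lambda|^{-m}$. Define the holomorphic function
\[\hat\phi(t):=\sum_{j>m}\frac{h_j}{\lambda^{-j}-\vartheta}\,t^j,\]
and put $\phi_0:=\phi-\hat\phi$. Then $\phi_0(t/\lambda)-\vartheta\phi_0(t)$ is a holomorphic polynomial of degree at most $m$. Consequently
\begin{equation}\label{eq:test}
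\ell_N(\phi)=\vartheta^N\big(\ell(\phi_0)+o(1)\big).
\end{equation}
This applies to $s$ with $\vartheta=\rho/\lambda$ and to $a$ with $\vartheta=\rho$. The same argument on $B$ applies to $u$ with $\vartheta=\rho/\lambda$ and to $b$ with $\vartheta=1/\lambda$.

We first treat case (II). Fix $r_0\in B\setminus\{0\}$, put $r=\rho^Mr_0$ in \eqref{eq:expand}, and apply $\ell_N$ in the variable $t$. Since $\RE\Delta=0$, Lemma \ref{le:expand} and \eqref{eq:test} give
\[\RE\big(\rho^{N+M}r_0\,\ell(a_0)\big)=o(|\rho|^{2N}).\]
This holds both for $M=N$ and for $M=N+1$. As $\rho$ is not real, $\ell(a_0)=0$. The test $\ell$ was arbitrary, so $a$ is real-analytic. In the same way $b$ is real-analytic, because $\lambda$ is not real.

Now apply both $\ell_N$ and $\ell'_M$ to \eqref{eq:expand}. Every term other than $s(t)u(r)$ is analytic in one of the two variables and contributes $o(\varepsilon^2)$. Therefore
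\[\RE\big((\rho/\lambda)^{N+M}\,\ell(s_0)\,\ell'(u_0)\big)=o(|\rho/\lambda|^{2N}).\]
As $\rho/\lambda$ is not real, $\ell(s_0)\ell'(u_0)=0$ for all $\ell$ and $\ell'$. Hence $s$ or $u$ is real-analytic.

Suppose that $s$ is the restriction of a real-analytic function $\tilde s$; the other case is symmetric. Let $t_0$ be homoclinic, and map a neighbourhood of it into $H_{r_0}$ as in Lemma \ref{le:unique}. By Lemma \ref{le:est}, at points of $\Lambda\cap H_{r_0}$ the line $E^s$ makes an angle $o(|x|)$ with the vertical. Pulling back the vertical direction, we obtain a holomorphic function near $t_0$ which differs from $s$ by $o(|t-t_0|)$ on $A$. Since $A$ has two independent tangent directions at $t_0$, it follows that $\bar\partial\tilde s(t_0)=0$. By density $\bar\partial\tilde s$ vanishes on $A$, and by Lemma \ref{le:unique} it vanishes identically. So $s$ is holomorphic.

In case (I) we apply the same two steps to $\Delta=0$, without taking real parts. They show directly that $a$ and $b$ are holomorphic, and then that $s$ or $u$ is holomorphic. This proves Proposition \ref{pr:slope}.

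\section{Proof of Theorem \ref{th:tech}}\label{se:tech}

The alternatives of Lemma \ref{le:cases} are symmetric under exchange of $f$ and $f^{-1}$, so we may assume that $s$ is holomorphic. Fix a small $R>0$ and let $D:=\{|x|<R\}$ and $D':=\{|x|<|\lambda|^{1/2}R\}$.

\subsection{All jets of the stable leaves are holomorphic}
Write
\[\xi_t(y)=t+\sum_{j\geq1}S_j(t)y^j,\]
so that $S_1=s$. We will show that every $S_j$ extends holomorphically from $A\cap D$ to $D'$. We use the following boundedness principle.

\begin{lemma}\label{le:bdd}
Let $\phi_n$ be bounded holomorphic functions on $D'$ such that
\[\sup_{D'}|\phi_{n+1}|\leq C\Big(1+\sup_D|\phi_n|\Big).\]
Suppose that for each $t\in A\cap D$ there are points $x_n\to t$ such that $\phi_n(x_n)$ is bounded. Then the $\phi_n$ are uniformly bounded on $D'$.
\end{lemma}

\begin{proof}
If not, the numbers $c_n:=\sup_D|\phi_n|$ are unbounded, so along a subsequence $c_{n+1}\geq c_n$ and $c_{n+1}\to\infty$. Along it the functions $\phi_{n+1}/c_{n+1}$ are uniformly bounded on $D'$. A limit function has maximum modulus $1$ on $\overline D$ and vanishes on $A\cap D$. This contradicts the identity theorem.
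\end{proof}

Fix a nonzero homoclinic $r_0\in B$, and abbreviate $H_{\rho^nr_0}$ and $\eta_{\rho^nr_0}$ to $H_n$ and $\eta_n$. The functions $\eta_n$ have no zeros and tend to $0$ together with their derivatives. For large $n$, each point of $H_{n+1}$ over $D'$ is the image of a point of $H_n$ over $D$. Below, $n$ is always large.

Each $H_n$ is a disc in $W^u(p)$, so it is the image under an iterate of $f$ of a subset of the $x$-axis close to $p$. Pushing forward the holomorphic extension of $s$, we obtain a holomorphic line field along $H_n$ which is transverse to $H_n$ and equals $E^s$ at the points of $\Lambda$. By the identity theorem, $f$ takes the field on $H_n$ to the field on $H_{n+1}$.

The field on $H_n$ is spanned by $(\phi_n,1+\phi_n\eta_n')$ for a holomorphic function $\phi_n(x)$. The map $Df$ acts on this coordinate by affine maps with bounded coefficients. At the intersection of $H_n$ with $V_t$ the value of $\phi_n$ is bounded as $n\to\infty$. By Lemma \ref{le:bdd} the $\phi_n$ are uniformly bounded. Hence the slopes $dx/dy$ of these fields are uniformly bounded holomorphic functions $m_n$ on $D'$.

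We claim that there are bounded holomorphic functions $M_0,M_1,\ldots$ on $D'$ such that, for each $j\geq0$ and $t\in A\cap D$,
\begin{equation}\label{eq:ode}
\xi_t'(y)=M^{(j)}(\xi_t(y),y)+O(y^j),\qquad M^{(j)}(x,y):=\sum_{i<j}M_i(x)y^i.
\end{equation}
This is trivial for $j=0$. Suppose that it holds for $j$, and regard $M^{(j)}$ as the slope of a line field. The difference between the slope of its image under $f$ and $M^{(j)}$ is bounded and holomorphic for $x\in D'$ and $y$ small. It is $O(y^j)$ along each $V_t$, since the stable leaves are invariant. By the identity theorem it is divisible by $y^j$, so it is uniformly $O(|y|^j)$.

Now put
\[\phi_n(x):=\frac{m_n(x)-M^{(j)}(x,\eta_n(x))}{\eta_n(x)^j}.\]
Near the $x$-axis, $Df$ acts on bounded slopes by uniformly Lipschitz maps, and $|y\circ f|\asymp|y|$. Together with the previous paragraph this gives the first hypothesis of Lemma \ref{le:bdd}. At the intersection of $H_n$ with $V_t$, the value of $\phi_n$ converges to the coefficient of $y^j$ in $\xi_t'(y)-M^{(j)}(\xi_t(y),y)$. So the $\phi_n$ are uniformly bounded. Taking $M_j$ to be any limit function gives \eqref{eq:ode} for $j+1$, and the claim follows.

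Solving \eqref{eq:ode} recursively expresses $S_j(t)$ as a polynomial in the values at $t$ of the $M_i$ and their derivatives. Thus $S_j$ extends holomorphically to $D'$.

\subsection{Convergence of the formal foliation}
Choose $R_1$ with $|\lambda|R_1<R$. For $|t|\leq R_1$, the map $f$ takes the formal curve $x=t+\sum_jS_j(t)y^j$ to the formal curve with parameter $\lambda t$. Indeed this is a sequence of holomorphic identities in $t$, each of which holds on $A$.

By Cauchy's estimates there is $Q_0\geq1$ such that $|S_i|\leq Q_0^i$ on $A\cap D$ for all $i$. Define
\[Q_j(t):=\max\Big\{Q_0,\ \max_{1\leq i\leq j}|S_i(t)|^{1/i}\Big\}.\]
We claim that $Q_j(\lambda t)\leq CQ_j(t)$ for $|t|\leq R_1$, with $C$ independent of $j$. To see this, fix a small $c>0$. The curve $x=t+\sum_{i\leq j}S_i(t)y^i$, restricted to $|y|<c/Q_j(t)$, stays within distance $3c$ of $(t,0)$. On it we have $f_2=\rho y(1+O(c))$. By Rouch\'e's theorem its image contains a graph over $|y|<c|\rho|/(2Q_j(t))$, and the height of this graph is bounded independently of $j$. Its first $j$ Taylor coefficients are $S_1(\lambda t),\ldots,S_j(\lambda t)$. Cauchy's estimates give the claim.

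The function $\log(Q_j/Q_0)$ is subharmonic, nonnegative, and zero on $A\cap D$. Let $q_j$ be its supremum on $|t|<R_1$. By (P1) and the claim,
\[q_j\leq(1-\omega)(q_j+\log C).\]
So $q_j$ is bounded independently of $j$. Hence $\xi(t,y):=t+\sum_jS_j(t)y^j$ converges on a neighbourhood of $(0,0)$.

Define a holomorphic function $X$ near $p$ by $x=\xi(X,y)$. Then $X\circ f=\lambda X$, and $X=t$ on $V_t$. Define $Y$ by the conditions that $\Omega=dX\wedge dY$ and that $Y=0$ on the $x$-axis. Since $f^*\Omega=\delta\Omega$, the function $Y\circ f-\rho Y$ depends only on $X$. It vanishes on the $x$-axis, so it is zero. The inverse $\Phi$ of the chart $(X,Y)$ therefore satisfies
\begin{equation}\label{eq:lin}
f(\Phi(X,Y))=\Phi(\lambda X,\rho Y).
\end{equation}
These coordinates have the properties in Lemma \ref{le:coord}, with $L=0$ and $\xi_t\equiv t$. We use them from now on, shrinking $D$, $A$ and $B$ accordingly.

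\subsection{The homoclinic transition maps are affine}
Let $t_0\in A$ be homoclinic, and choose $m$ such that $f^m(t_0,0)=(0,r_0)$ with $r_0\in B$ small. The map $f^m$ takes pieces of the vertical lines $V_t$, for $t\in A$ close to $t_0$, into vertical lines. By the identity theorem it preserves the vertical foliation near $(t_0,0)$. Thus
\[X\circ f^m=h(X)\]
there, where $h$ is holomorphic, $h(t_0)=0$ and $h'(t_0)\neq0$.

Pulling back $\theta_0=dX$ by $f^m$ shows that $\theta_{t_0}$ is a constant multiple of $dX$, and hence equals $dX$. By density and continuity,
\begin{equation}\label{eq:dX}
\theta_t=dX\quad\text{for all }t\in A.
\end{equation}
So $\alpha_t=0$, and \eqref{eq:Delta-coord} becomes $\Delta(t,r)=\beta_r(t)$. In case (I) it follows at once that $\beta_r\equiv0$. In case (II), Lemma \ref{le:unique} gives $\RE\beta_r\equiv0$, and again $\beta_r\equiv0$ because $\beta_r(0)=0$.

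Consequently $dX\wedge\theta'_{r_0}=\Omega$ along $H_{r_0}$. We pull this identity back by $f^m$ to the $X$-axis near $t_0$. The field $\theta'_{r_0}$ becomes a constant multiple of $\theta'_0=dY$, the form $dX$ becomes $h'(X)\,dX$, and $\Omega$ becomes $\delta^m\Omega$. Hence $h'$ is constant, and $h$ is affine.

\subsection{The linearisation is entire}
By \eqref{eq:dX}, for $t\in A$ the curve $Y\mapsto\Phi(t,Y)$ is the flow line of $\partial_Y$, which is a constant multiple of the field $v_{(t,0)}$ of \S\ref{ss:cov}. By \eqref{eq:entire} this curve is entire and lies in a stable manifold.

Write $\Phi=\sum_j\Phi_j(X)Y^j$. The subharmonic functions $\frac1j\log\|\Phi_j\|$ are uniformly bounded above on $D$ and tend to $-\infty$ on $A\cap D$. By (P2), $\Phi$ is holomorphic on $D\times\C$. By \eqref{eq:lin} it extends to an entire map $\C^2\to\C^2$.

The function $G^+\circ\Phi$ is plurisubharmonic and vanishes on $A\times\C$. By (P3) it is bounded on $D\times\C$, so by Liouville's theorem it does not depend on $Y$ there. Using \eqref{eq:lin} we conclude that
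\[G^+(\Phi(X,Y))=g(X),\qquad g(\lambda X)=d\,g(X)\]
on all of $\C^2$. The function $g\geq0$ is continuous and subharmonic, is harmonic where it is positive, and has polynomial growth. It is not identically zero, since otherwise the entire curve $W^u(p)$ would lie in the compact set $K$.

\subsection{Conclusion of the proof}
Fix a nonzero homoclinic $t_0\in A$, with $m$ and $h$ as above. The identity $G^+\circ f^m=d^mG^+$ gives $g\circ h=d^mg$ near $t_0$. Thus the affine map $T:=\lambda^{-m}h$, which has the form $T(X)=c(X-t_0)$, satisfies $g\circ T=g$ near $t_0$.

We claim that $g\circ T=g$ on all of $\C$. By (P4) the set $\{g>0\}$ has finitely many components. Multiplication by $\lambda$ permutes them, so each component $U$ has $0$ in its closure. Hence $g=g\circ T$ on a nonempty open subset of $T^{-1}U$. Let $V$ be a component of $\{g>0\}\cap T^{-1}U$ which meets this subset. Both functions are harmonic on $V$, so they agree there. At a boundary point of $V$ in $T^{-1}U$ we would have $g=0<g\circ T$, which is impossible by continuity. So $V=T^{-1}U$, and this set is a component of $\{g>0\}$. Thus $T^{-1}$ maps the finite set of components injectively, hence bijectively, to itself. The claim follows.

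Conjugating $T$ by $X\mapsto\lambda^nX$ gives
\[g\big(c(X-\lambda^{-n}t_0)\big)=g(X)\qquad\text{for all }n\geq0\text{ and }X\in\C.\]
Letting $n\to\infty$ we obtain $g(cX)=g(X)$. Therefore every $\lambda^{-n}t_0$ is a period of $g$. The group of periods is closed and not discrete, so it contains a real line. Hence $g$ is a nonconstant convex function of one real linear coordinate. Its zero set is invariant under multiplication by $\lambda$, so it is either a line through $0$ or a half-plane bounded by such a line.

Since $K^+=\{G^+=0\}$ and $\Phi$ is biholomorphic near $0$, the set $J^+$ is near $p$ the image under $\Phi$ of the product of a real line with $\C$. In particular $J^+\cap W^u_\loc(p)$ is a real-analytic curve near $p$. This contradicts Theorem \ref{th:cd}. The proof of Theorem \ref{th:tech}, and hence of Theorem \ref{th:main}, is complete.

\end{document}
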